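\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Lemma}[Theo]{Lemma}
\theoremstyle{definition}
\newtheorem{Exam}[Theo]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\dv}{\operatorname{\underline{dim}}}

\begin{document}

\title[Finiteness of quiver moduli]{Finiteness of quiver moduli spaces in each dimension}
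\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over an algebraically closed field of characteristic zero, only finitely many varieties of a given dimension occur as moduli spaces of semi-stable representations of quivers. No hypothesis is made on the quiver, the dimension vector or the stability condition. Finiteness was previously known for thin dimension vectors, for affine quotients, and for stable dimension vectors subject to a further constraint. For generic stability conditions and stable dimension vectors, we show that in each dimension greater than one there are only finitely many moduli stacks. The proof uses reflections of graded modules over the preprojective algebra to bound the entries of the dimension vector. It then shows that the semi-stable objects lie in a perpendicular category, described by a quiver with relations of bounded size.
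\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Moduli spaces of a given dimension}
Let $k$ be an algebraically closed field of characteristic zero, and let $Q$ be a finite quiver. Loops and oriented cycles are allowed. To a dimension vector $\beta$ and an integral stability condition $\theta$, King \cite{King} attaches a variety $M(Q,\beta,\theta)$ which parametrizes the $\theta$-semi-stable representations of dimension vector $\beta$, up to Jordan--H\"older factors. It is projective when $Q$ is acyclic. We call any non-empty variety of this form a \emph{quiver moduli space}.

The dimension of $M(Q,\beta,\theta)$ bounds neither the number of vertices of $Q$ nor the entries of $\beta$. The question therefore arises whether there are finitely or infinitely many quiver moduli spaces of a given dimension.

Finiteness is known in several cases. When all entries of $\beta$ equal one, the moduli space is toric, and finiteness comes from the combinatorics of flow polytopes; see Altmann--van Straten \cite{AvS}, Altmann--Nill--Schwentner--Wiesner \cite{ANSW} and Domokos--Jo\'o \cite{DJ}. The affine case $\theta=0$ is the subject of the work of Bocklandt, Le Bruyn and Van de Weyer \cite{BLV}. The closest result to ours is due to Domokos \cite{Do}. He proved finiteness for projective moduli spaces when $\beta$ is $\theta$-stable and satisfies a further constraint, using reductions of the pair $(Q,\beta)$ and an analysis of the fundamental region. To our knowledge, the general question has remained open. We answer it as follows.

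{\renewcommand{\theTheo}{\ref{main}}
\begin{Theo}
For each $N\ge 0$, there are only finitely many quiver moduli spaces of dimension $N$, up to isomorphism.
\end{Theo}
\addtocounter{Theo}{-1}}

Applied to star-shaped quivers, this gives a statement of classical invariant theory.

{\renewcommand{\theTheo}{\ref{flags}}
\begin{Cor}
For each $N$, only finitely many $N$-dimensional varieties, up to isomorphism, are GIT quotients of a product of partial flag varieties of $k^r$ by $\SL_r$. Here $r$, the number and types of the factors, and the ample line bundle are all allowed to vary.
\end{Cor}
\addtocounter{Theo}{-1}}

\subsection*{Moduli stacks}
We deduce Theorem \ref{main} from a finer result. Write $\M(Q,\beta,\theta)$ for the stack of $\theta$-semi-stable representations of dimension vector $\beta$. Say that $\beta$ is \emph{$\theta$-stable} if some representation of dimension vector $\beta$ is. Say that $\theta$ is \emph{generic} for $\beta$ if the only vectors $0\le\gamma\le\beta$ with $\theta(\gamma)=0$ are those proportional to $\beta$. We do not assume that $\beta$ is indivisible.

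{\renewcommand{\theTheo}{\ref{stacks}}
\begin{Theo}
Let $N\ge2$. Consider the triples $(Q,\beta,\theta)$ such that $\theta$ is generic for $\beta$, the vector $\beta$ is $\theta$-stable, and the moduli space has dimension $N$. The stacks $\M(Q,\beta,\theta)$ fall into finitely many isomorphism classes. Each is an open and closed substack of a stack of semi-stable representations of a quiver with relations, of total dimension at most $cN^4$, where $c$ is an absolute constant.
\end{Theo}
\addtocounter{Theo}{-1}}

The genericity hypothesis cannot be dropped from this statement; see Example \ref{nongeneric}.

\subsection*{Semi-stable objects and perpendicular categories}
Part of our argument resembles the work of Ingalls, Paquette and Thomas \cite{IPT} on Euclidean quivers. They describe the semi-stable objects for a given $\theta$ by placing them in the perpendicular category of a rigid object, which is again a category of representations, with fewer vertices. They also study stability conditions up to the equivalence relation of having the same semi-stable objects. Both ideas have analogues here, one dimension vector at a time. The first removes the superfluous vertices, and the second leaves finitely many cases.

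Before those vertices can be removed, the entries of $\beta$ must be bounded. One would like to reflect $\beta$ into the fundamental region. But classical reflection functors exist only at sinks and sources, and the Weyl group may require reflections elsewhere. We therefore regard representations of $Q$ as \emph{graded} modules over the preprojective algebra, concentrated in degree zero. Graded modules can be reflected at any loop-free vertex, without changing the moduli stack. These reflections are a graded form of known functors \cite{Ma,BK,SY}, and the moduli spaces involved are graded quiver varieties in the sense of Nakajima \cite{Na}.

In the fundamental region, the entries of $\beta$ are bounded in terms of $N$, and so is $Q$, except that it may contain long chains of vertices of valence two. Bounds of this kind are known; compare \cite{HO,Do}. The main new point is Proposition \ref{model}. On all but a bounded part of a chain, the grading splits every semi-stable module into two strands, one propagated isomorphically from each end. The semi-stable modules thus lie in a perpendicular category of bounded size. The grading is essential: without it, already the affine diagrams give the infinitely many minimal resolutions of Kleinian singularities, all of dimension two.

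\section{Some invariant theory}\label{prelim}

Let $Q=(Q_0,Q_1)$ be a finite quiver, and write $s(a)$ and $t(a)$ for the source and target of an arrow $a$. The Euler form on $\Z^{Q_0}$ is
$$\langle \beta,\gamma\rangle=\sum_{i\in Q_0}\beta_i\gamma_i-\sum_{a\in Q_1}\beta_{s(a)}\gamma_{t(a)}.$$
Put $q(\beta)=\langle\beta,\beta\rangle$ and $(\beta,\gamma)=\langle\beta,\gamma\rangle+\langle\gamma,\beta\rangle$. Let $e_i$ be the standard basis vectors. For a vertex $i$ without loops, the reflection $s_i(\beta)=\beta-(\beta,e_i)e_i$ preserves $q$.

A \emph{relation} is a linear combination of paths with a common source and a common target. For a finite set $I$ of relations, let $\rep(Q,I,\beta)$ be the affine scheme of representations of dimension vector $\beta$ which satisfy $I$. The group $\GL(\beta)=\prod_i\GL_{\beta_i}$ acts on it. When $I$ is empty we omit it, and $\rep(Q,\beta)$ is an affine space.

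A \emph{stability condition}, or \emph{weight}, for $\beta$ is a linear map $\theta\colon\Z^{Q_0}\to\R$ with $\theta(\beta)=0$. We write $\theta(V)$ for its value on the dimension vector $\dv V$. A representation $V$ of dimension vector $\beta$ is \emph{$\theta$-semi-stable} if $\theta(V')\le0$ for all subrepresentations $V'$. It is \emph{$\theta$-stable} if moreover it is non-zero and the inequality is strict for $0\ne V'\ne V$. The semi-stable points form an open subscheme $U$ of $\rep(Q,I,\beta)$, and we set
$$\M(Q,I,\beta,\theta)=[U/\GL(\beta)].$$
This stack classifies families of representations on vector bundles which satisfy $I$ and have semi-stable fibres.

Two weights for $\beta$ are \emph{$\beta$-equivalent} if they have the same sign ($+$, $0$ or $-$) on every $\gamma$ with $0\le\gamma\le\beta$. This is a version, for a single dimension vector, of the ss-equivalence of \cite{IPT}.

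\begin{Lemma}\label{classes}
There are finitely many $\beta$-equivalence classes, and each contains an integral weight. Equivalent weights have the same semi-stable and the same stable representations of dimension vector $\beta$. The class of a generic weight contains a real weight which is non-zero on all of $\Z^{Q_0}\setminus\Q\beta$.
\end{Lemma}

\begin{proof}
A class is defined by finitely many rational linear equations and strict inequalities, which gives the first two assertions. The class of a generic weight is open in the real vector space $\{\theta\mid\theta(\beta)=0\}$. It is therefore not covered by countably many hyperplanes of that space.
\end{proof}

Suppose that $\theta$ is integral. A function $f$ has \emph{weight $\theta$} if $g\cdot f=\prod_i\det(g_i)^{\theta(e_i)}f$ for all $g\in\GL(\beta)$. For a $\GL(\beta)$-scheme $Y$, let $k[Y]_\theta$ be the space of regular functions of weight $\theta$. Put
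$$R=\bigoplus_{m\ge0}R_m,\qquad R_m=k[\rep(Q,I,\beta)]_{m\theta},\qquad M(Q,I,\beta,\theta)=\Proj R.$$
We recall the following from \cite{King}.

\begin{Prop}[King]\label{King}
Let $\theta$ be integral, and write $M=M(Q,I,\beta,\theta)$.
\begin{enumerate}[$(1)$]
\item A point lies in $U$ if and only if some element of some $R_m$, $m>0$, does not vanish at it.
\item The map $U\to M$ is a good quotient, and $M$ is projective over $\Spec R_0$. The closed points of $M$ correspond to the direct sums of stable representations, and a semi-stable representation is sent to the sum of its Jordan--H\"older factors.
\item If $I$ is empty and $U$ is not, then $M$ is an irreducible normal variety. If in addition $\beta$ is $\theta$-stable, then the stable representations give a dense open subset of $M$, and $\dim M=1-q(\beta)$.
\end{enumerate}
\end{Prop}

The next lemma is standard. We include the proof, since we need the case $m=0$ as well.

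\begin{Lemma}\label{extend}
Suppose that $I$ is empty, $\theta$ is integral, and $U\ne\emptyset$. Then $k[U]_{m\theta}=R_m$ for all $m\ge0$.
\end{Lemma}

\begin{proof}
Let $f_1,\dots,f_r$ be homogeneous elements of positive degree which generate $R$ over $R_0$, and let $g\in k[U]_{m\theta}$. Since $g$ is regular wherever $f_i\ne0$, there is an $n$ with $f_i^ng\in R$ for all $i$. For $l$ large, $R_{\ge l}$ is contained in the ideal generated by the $f_i^n$, so $gR_{\ge l}\subseteq R_{\ge l}$. As $R_{\ge l}$ is a non-zero finitely generated module over the domain $R$, the rational function $g$ is integral over the polynomial ring $k[\rep(Q,\beta)]$. Hence it is a polynomial.
\end{proof}

\section{Perpendicular categories and contraction of arrows}

An arrow $a$ induces a map between two projective representations. A representation $V$ is perpendicular to this map, in the sense of \cite{GL,Sch}, precisely when $V_a$ is invertible. This is the only kind of perpendicular category we shall need.

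Let $F$ be a set of arrows whose underlying graph is a forest, and suppose that $\beta_{s(a)}=\beta_{t(a)}$ for all $a\in F$. Let $\bar Q$ be the quiver obtained by contracting the arrows of $F$. Let $\bar I$ be obtained from $I$ by replacing these arrows by identities, and let $\bar\beta$ be the induced dimension vector. For a weight $\theta$, define $\bar\theta$ at a vertex of $\bar Q$ to be the sum of the $\theta(e_i)$ over the vertices $i$ lying above it. The representations of $(Q,I)$ which are invertible on $F$ form a category equivalent to that of the representations of $(\bar Q,\bar I)$.

\begin{Prop}\label{contract}
Let $\theta$ be integral. Suppose that every $\theta$-semi-stable representation of $(Q,I)$ of dimension vector $\beta$ is invertible on all arrows of $F$. Then $\M(Q,I,\beta,\theta)$ is isomorphic to an open and closed substack of $\M(\bar Q,\bar I,\bar\beta,\bar\theta)$.
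\end{Prop}

\begin{proof}
Put $G=\GL(\beta)$, and view $H=\GL(\bar\beta)$ as a subgroup of $G$, embedded diagonally along each tree of $F$. Identify $X=\rep(\bar Q,\bar I,\bar\beta)$ with the closed subscheme of $\rep(Q,I,\beta)$ on which the arrows of $F$ are identity matrices. Since $F$ is a forest, the open subscheme on which these arrows are invertible is $G\times^HX$. By hypothesis it contains $U$. Thus $U=G\times^HU'$, where $U'=U\cap X$, and
$$\M(Q,I,\beta,\theta)\cong[U'/H].$$

Let $\bar U\subseteq X$ be the $\bar\theta$-semi-stable locus, with quotient map $\pi\colon\bar U\to\bar M$. A function of weight $m\theta$ restricts to a function of weight $m\bar\theta$ on $X$. By Proposition \ref{King}(1), $U'$ is a union of non-vanishing loci of such restrictions, with $m>0$. Hence $U'=\pi^{-1}(M')$ for an open subscheme $M'$ of $\bar M$. This $M'$ is a good quotient of $U'$ by $H$, and so it is isomorphic to $M(Q,I,\beta,\theta)$.

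Restriction of invariants gives a separated morphism $\bar M\to\Spec R_0$. Its restriction to $M'$ is projective, by Proposition \ref{King}(2). The inclusion $M'\to\bar M$ is therefore proper, and $M'$ is closed in $\bar M$. It follows that $U'$ is open and closed in $\bar U$.
\end{proof}

\section{Graded modules and reflections}

For each arrow $a$ of $Q$, introduce an arrow $a^*$ in the opposite direction, and put $a^{**}=a$. Let $\Omega$ be the set of all arrows, old and new. For $a\in Q_1$, set
$$\deg a=0,\qquad\deg a^*=1,\qquad\varepsilon(a)=1,\qquad\varepsilon(a^*)=-1.$$
Thus $\deg h+\deg h^*=1$ for all $h\in\Omega$. A \emph{graded module} $V$ consists of finite-dimensional graded vector spaces $V_i=\bigoplus_{p\in\Z}V_{i,p}$, for $i\in Q_0$, and maps $V_h\colon V_{s(h)}\to V_{t(h)}$ of degree $\deg h$, for $h\in\Omega$, such that
\begin{equation}\label{mesh}
\sum_{t(h)=i}\varepsilon(h)V_hV_{h^*}=0\qquad\text{for all }i\in Q_0.
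\end{equation}
Submodules are always graded. The \emph{graded dimension vector} of $V$ is $d=(\dim V_{i,p})_{i,p}$, and $|d|=\dv V=(\dim V_i)_i$ is its ordinary dimension vector. A weight $\theta$ for $|d|$ defines semi-stability and stability of graded modules as before. We denote by $\M^{\rm gr}(Q,d,\theta)$ the stack of $\theta$-semi-stable graded modules with graded dimension vector $d$.

Graded modules with graded dimension vector $d$ are representations of a finite quiver with relations, which we call $(Q_d,I_d)$. Its vertices are the pairs $(i,p)$ with $d_{i,p}\ne0$. It has an arrow $(s(h),p)\to(t(h),p+\deg h)$ whenever both ends are vertices, and $I_d$ consists of the homogeneous components of \eqref{mesh}. So $\M^{\rm gr}(Q,d,\theta)$ is a stack of the kind considered in Section \ref{prelim}, where the vertex $(i,p)$ has weight $\theta(e_i)$.

If $d$ is concentrated in degree zero, then all the maps $V_{a^*}$ vanish and \eqref{mesh} is automatic. In this case,
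\begin{equation}\label{degzero}
\M^{\rm gr}(Q,d,\theta)=\M(Q,|d|,\theta).
\end{equation}

The ungraded form of the next proposition is known; see \cite{Ma,SY}. We give a proof which keeps track of gradings and of families.

\begin{Prop}\label{reflect}
Let $i$ be a vertex without loops. Suppose that $\theta(e_i)\ne0$ and that $\M^{\rm gr}(Q,d,\theta)$ is non-empty. Then there are a graded dimension vector $d'$ with $|d'|=s_i|d|$ and an isomorphism
$$\M^{\rm gr}(Q,d,\theta)\cong\M^{\rm gr}(Q,d',\theta\circ s_i)$$
under which stable modules correspond to stable modules.
\end{Prop}

\begin{proof}
For a graded module $V$, put $\tilde V=\bigoplus_{t(h)=i}V_{s(h)}$, where the degrees in the summand indexed by $h$ are raised by $\deg h$. The arrows at $i$ give maps
$$\inn=(\varepsilon(h)V_h)_h\colon\tilde V\to V_i,\qquad\out=(V_{h^*})_h\colon V_i\to\tilde V,$$
of degrees $0$ and $1$. The relation at $i$ says that $\inn\circ\out=0$. The relations at the other vertices involve the arrows at $i$ only through the diagonal blocks of $\varphi=\out\circ\inn$.

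Consider the following data:
\begin{itemize}
\item graded spaces $V_j$ for $j\ne i$, and maps for the arrows not incident to $i$;
\item an endomorphism $\varphi$ of $\tilde V$, of degree one, such that the relations at all $j\ne i$ hold;
\item a graded subspace $K$ of $\tilde V$ with $\im\varphi\subseteq K\subseteq\ker\varphi$.
\end{itemize}
These data determine two graded modules $V^-$ and $V^+$. For the first, $V_i^-=\tilde V/K$, the map $\inn$ is the projection, and $\out$ is induced by $\varphi$. For the second, $V_i^+$ is $K$ with its degrees lowered by one, the map $\out$ is the inclusion, and $\inn$ is induced by $\varphi$.

A graded module with $\inn$ surjective is of the form $V^-$, with $K=\ker\inn$. A graded module with $\out$ injective is of the form $V^+$, with $K=\im\out$. These constructions are functorial for isomorphisms. They apply unchanged to families, where $K$ is a subbundle, and they commute with base change. So we obtain an isomorphism between the stack of modules with $\inn$ surjective and the stack of modules with $\out$ injective. The graded dimension vectors of $V^-$ and $V^+$ determine one another, and $\dv V^+=s_i\dv V^-$.

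The statement is symmetric in $\theta$ and $\theta'=\theta\circ s_i$, so we may suppose that $\theta(e_i)<0<\theta'(e_i)$. The cokernel of $\inn$ is a quotient module concentrated at $i$, and the kernel of $\out$ is a submodule concentrated at $i$. Hence $\inn$ is surjective on every $\theta$-semi-stable module, and $\out$ is injective on every $\theta'$-semi-stable module. It remains to compare the stability of $V^-$ with that of $V^+$.

Call a collection of graded subspaces $W_j\subseteq V_j$, $j\ne i$, \emph{admissible} if it is preserved by the arrows not incident to $i$ and satisfies $\varphi(\tilde W)\subseteq\tilde W$. Every submodule of $V^-$ or $V^+$ gives an admissible collection. Conversely, an admissible collection extends to a smallest submodule $W^-$ of $V^-$, with $W_i^-=(\tilde W+K)/K$. It also extends to a largest submodule $W^+$ of $V^+$, with $W_i^+=\tilde W\cap K$. Since $\dim W_i^-+\dim W_i^+=\dim\tilde W$, we have $\dv W^+=s_i\dv W^-$, and so
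$$\theta(W^-)=\theta'(W^+).$$
By the signs of $\theta(e_i)$ and $\theta'(e_i)$, any other extension of the same collection has strictly smaller weight. The zero collection gives $W^\pm=0$, and the full collection gives $W^\pm=V^\pm$. Therefore $V^-$ is $\theta$-semi-stable, or $\theta$-stable, if and only if $V^+$ is $\theta'$-semi-stable, or $\theta'$-stable, respectively.
\end{proof}

\begin{Exam}
Let $Q$ have one arrow $a\colon1\to2$ and four arrows $b_1,\dots,b_4\colon2\to3$. Take $\beta=(1,3,1)$ and $\theta=(1,1,-4)$. A representation is semi-stable when $k\to k^3$ and $k^3\to k^4$ are both injective, so the moduli space is the variety of flags of type $(1,3)$ in $k^4$.

The only reflection which decreases $\beta$ is $s_2$, and the vertex $2$ is neither a sink nor a source. After reflecting, the space at $2$ has dimension one in each of the degrees $0$ and $1$. The arrows $b_r$ give a vector in $k^4$, the arrows $b_r^*$ give a covector, and \eqref{mesh} says that the two are orthogonal. The same flag variety now appears as the incidence divisor in $\PP^3\times\PP^3$.
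\end{Exam}

\section{The fundamental region}\label{fund}

In this section, $Q$ is connected, and $\beta$ is a vector with positive entries such that
$$(\beta,e_i)\le0\ \text{ for all }i\in Q_0,\qquad q(\beta)=1-N<0.$$
We put
$$\kappa=2N-2,\qquad D=18\kappa.$$
The \emph{valence} of a vertex $i$ is the number of $h\in\Omega$ with $t(h)=i$. Let $B$ be the set of vertices with $(\beta,e_i)<0$, and let $Z$ be its complement. A vertex is \emph{ordinary} if it lies in $Z$, is not adjacent to $B$, and has valence two. Otherwise it is \emph{special}.

A \emph{chain} is a path $v_0,v_1,\dots,v_{l+1}$ in the underlying graph, with $l\ge0$ and with distinct edges, such that $v_0$ and $v_{l+1}$ are special and the other vertices are ordinary. We allow $v_0=v_{l+1}$, and we identify a chain with its reverse.

We use two standard facts about an indecomposable symmetric generalized Cartan matrix $C$; see \cite[Theorem 4.3 and Corollary 4.3]{Kac}. If there is a vector $u$ with positive entries such that $Cu\ge0$ and $Cu\ne0$, then $C$ is of Dynkin type. If $C$ is of Dynkin type and $Cu\ge0$, then $u\ge0$.

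\begin{Lemma}\label{shape}
With the above notation, the following hold.
\begin{enumerate}[$(1)$]
\item The full subgraph on $Z$ is a disjoint union of Dynkin diagrams.
\item All entries of $\beta$ are at most $D$.
\item There are at most $16\kappa$ special vertices, and the sum of their valences is at most $51\kappa$.
\item Each edge lies in exactly one chain, and there are at most $26\kappa$ chains.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $p_i=-(\beta,e_i)$, so that
\begin{equation}\label{nbrs}
\sum_{t(h)=i}\beta_{s(h)}=2\beta_i+p_i.
\end{equation}
We have $\sum_i\beta_ip_i=-2q(\beta)=\kappa$. Hence $B$ is non-empty, and each of $|B|$, $\sum_{i\in B}\beta_i$ and $\sum_{i\in B}p_i$ is at most $\kappa$. Summing \eqref{nbrs} over $B$, we see that the valences of the vertices in $B$ add up to at most $3\kappa$. We also see that $\beta_j\le3\kappa$ whenever $j$ is adjacent to $B$.

If $i\in Z$ carried a loop, then by \eqref{nbrs} it would carry no other edge. It would then be the only vertex of $Q$, contradicting $B\ne\emptyset$. Let $\Delta$ be a connected component of the subgraph on $Z$, with Cartan matrix $C$. For $i\in\Delta$, the entry $(C\beta|_\Delta)_i$ is the sum of the values of $\beta$ at the neighbours of $i$ in $B$, counted with multiplicity. These entries are non-negative, and not all of them are zero since $Q$ is connected. This proves (1). It also shows that there are at most $3\kappa$ components.

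Let $\delta$ be the highest root of $\Delta$, so that $C\delta\ge0$ and $1\le\delta_i\le6$. Put $u=3\kappa\delta-\beta|_\Delta$, and let $\Delta'$ be the set of vertices of $\Delta$ not adjacent to $B$. Then $u_i\ge0$ for $i\in\Delta\setminus\Delta'$, and $(Cu)_i\ge0$ for $i\in\Delta'$. If $C'$ is the Cartan matrix of $\Delta'$, these two facts give $C'u|_{\Delta'}\ge0$. Hence $u\ge0$, and (2) follows.

A Dynkin diagram has at most four vertices of valence other than two. Thus $Z$ contains at most $3\kappa+4\cdot3\kappa=15\kappa$ special vertices, and each meets at most three edges inside $Z$. At most $3\kappa$ edges join $Z$ to $B$. The valences of all special vertices therefore add up to at most $3\kappa+45\kappa+3\kappa$, which proves (3).

By (1), no cycle consists of ordinary vertices only. So each edge extends uniquely to a chain. Each chain contributes two to the sum of the valences in (3), and (4) follows.
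\end{proof}

The lengths of the chains are not bounded in terms of $N$. For instance, an edge whose ends have the same dimension can be subdivided any number of times without changing $q(\beta)$.

\section{Long chains --- proof of Theorem \ref{stacks}}

We keep the notation of Section \ref{fund} until the end of Proposition \ref{model}. Fix a graded dimension vector $d$ with $|d|=\beta$, and a weight $\theta$ for $\beta$ such that
\begin{equation}\label{neg}
\theta(e_i)<0\qquad\text{for all }i\in Z.
\end{equation}
We assume that $\M^{\rm gr}(Q,d,\theta)$ is non-empty.

Consider a chain $v_0,\dots,v_{l+1}$. For a graded module $V$, write $V_j$ for the space at $v_j$, and write
$$x_j\colon V_j\to V_{j+1},\qquad y_j\colon V_{j+1}\to V_j\qquad(0\le j\le l)$$
for the two maps over the $j$-th edge. Then $\deg x_j+\deg y_j=1$. The relation at $v_j$ reads
\begin{equation}\label{chainrel}
x_{j-1}y_{j-1}=\pm\,y_jx_j\qquad(1\le j\le l),
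\end{equation}
where the sign depends only on the orientation of $Q$. Define graded subspaces $L_j$ and $R_j$ of $V_j$ by
$$L_0=V_0,\quad L_{j+1}=x_jL_j,\qquad R_{l+1}=V_{l+1},\quad R_j=y_jR_{j+1}.$$

\begin{Lemma}\label{generate}
If $V$ is $\theta$-semi-stable, then $V_j=L_j+R_j$ for $1\le j\le l$.
\end{Lemma}

\begin{proof}
We claim that $y_jL_{j+1}\subseteq L_j$ for $0\le j\le l$. This is clear for $j=0$. For $j\ge1$, the relation \eqref{chainrel} and induction give
$$y_jL_{j+1}=y_jx_jL_j=x_{j-1}y_{j-1}L_j\subseteq x_{j-1}L_{j-1}=L_j.$$
Symmetrically, $x_jR_j\subseteq R_{j+1}$. Hence the spaces $L_j+R_j$ at $v_1,\dots,v_l$, together with the whole of $V$ at all other vertices, form a submodule. The quotient is supported on $Z$. If it were non-zero, it would have negative weight by \eqref{neg}, contradicting semi-stability.
\end{proof}

We now use the grading. Let $A_0$ be the set of degrees occurring in $V_0$, and let $A'_{l+1}$ be the set of degrees occurring in $V_{l+1}$. Put
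$$A_{j+1}=A_j+\deg x_j,\qquad A'_j=A'_{j+1}+\deg y_j.$$
These sets depend only on $d$, and each has at most $D$ elements. The space $L_j$ is concentrated in the degrees $A_j$, and $R_j$ is concentrated in the degrees $A'_j$.

Call $v_j$ \emph{separated} if $1\le j\le l$ and $A_j\cap A'_j=\emptyset$. If $v_j$ is separated and $V$ is semi-stable, then Lemma \ref{generate} gives
\begin{equation}\label{split}
V_j=L_j\oplus R_j,\qquad L_j=\bigoplus_{p\in A_j}V_{j,p},\qquad R_j=\bigoplus_{p\in A'_j}V_{j,p}.
\end{equation}
In particular, $\dim L_j$ and $\dim R_j$ are then the same for all semi-stable $V$. Call the $j$-th edge \emph{good} if $v_j$ and $v_{j+1}$ are both separated, $\dim L_j=\dim L_{j+1}$, and $\dim R_j=\dim R_{j+1}$. Call it \emph{bad} otherwise.

\begin{Lemma}\label{good}
A chain has at most $2D^2+2D+2$ bad edges. If the $j$-th edge is good, then $x_j\colon L_j\to L_{j+1}$ and $y_j\colon R_{j+1}\to R_j$ are isomorphisms for every semi-stable $V$.
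\end{Lemma}

\begin{proof}
Write $A_j=A_0+a_j$ and $A'_j=A'_{l+1}+a'_j$, where $a_j=\sum_{r<j}\deg x_r$ and $a'_j=\sum_{r\ge j}\deg y_r$. The difference $a_j-a'_j$ increases by $\deg x_j+\deg y_j=1$ when $j$ increases by one. The sets $A_j$ and $A'_j$ meet only if this difference lies in $A'_{l+1}-A_0$, a set with at most $D^2$ elements. So at most $D^2$ of the vertices $v_1,\dots,v_l$ fail to be separated. Counting the two end edges, at most $2D^2+2$ edges have an end which is not separated.

Fix one semi-stable $V$. The integers $\dim L_j$ are non-increasing in $j$, and the integers $\dim R_j$ are non-decreasing. All lie between $0$ and $D$. Thus they change along at most $2D$ edges, which proves the bound. Finally, the two maps in the statement are surjective by definition. Over a good edge, they are maps between spaces of equal dimension.
\end{proof}

\begin{Prop}\label{model}
There is an absolute constant $c$ with the following property. The stack $\M^{\rm gr}(Q,d,\theta)$ is isomorphic to an open and closed substack of some $\M(\Gamma,J,\gamma,\eta)$, where:
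\begin{enumerate}[$(a)$]
\item the numbers of vertices and arrows of $\Gamma$, and the sum of the entries of $\gamma$, are at most $cN^4$;
\item $J$ consists of at most $cN^4$ relations, each a sum, with signs, of at most $cN$ paths of length at most two.
\end{enumerate}
\end{Prop}

\begin{proof}
Divide the ordinary vertices of each chain into \emph{runs}, that is, maximal sequences of consecutive vertices joined by good edges. A run may consist of a single vertex. A chain has no more runs than bad edges.

Let $v_a,\dots,v_b$ be a run with $a<b$. By \eqref{split}, each vertex $(v_j,p)$ of $Q_d$ above this run satisfies exactly one of $p\in A_j$ and $p\in A'_j$. Call it \emph{left} in the first case and \emph{right} in the second. An arrow of $Q_d$ over a good edge joins two left vertices or two right vertices. Indeed, for $x_j$ we have $p\in A_j$ if and only if $p+\deg x_j\in A_{j+1}$, and for $y_j$ we have $p\in A'_{j+1}$ if and only if $p+\deg y_j\in A'_j$.

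Let $F$ be the following set of arrows of $Q_d$. Over each good edge of each chain, take the components of $x_j$ joining left vertices and the components of $y_j$ joining right vertices. The underlying graph of $F$ is a disjoint union of paths. By Lemma \ref{good}, every arrow of $F$ joins vertices of equal dimension and is invertible on every semi-stable module. Using Lemma \ref{classes} for the quiver $Q_d$, replace our weight by an equivalent integral one. Proposition \ref{contract} now identifies $\M^{\rm gr}(Q,d,\theta)$ with an open and closed substack of a stack of semi-stable representations of the contracted quiver with relations.

Consider the effect of the contraction on the run $v_a,\dots,v_b$. The sums of the spaces at the left vertices over $v_a,\dots,v_b$ become a single graded space $L$, up to shifts of degree, and the maps $x_j$ become the identity of $L$. The maps $y_j$, for $a\le j<b$, become endomorphisms $z_j$ of $L$ of degree one. The relation \eqref{chainrel} at $v_j$, for $a<j<b$, becomes $z_{j-1}=\pm z_j$ on $L$.

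We may therefore discard these relations together with the arrows $z_{a+1},\dots,z_{b-1}$, provided that we substitute $\pm z_a$ for $z_{b-1}$ in the relation at $v_b$. This changes neither the scheme of representations, nor the group action, nor the subrepresentations of any point. We treat the right vertices in the same way, with the roles of $x_j$ and $y_j$ exchanged. Having done so for every run, call the result $(\Gamma,J,\gamma,\eta)$.

It remains to count. Each special vertex and each run contributes at most $D$ to the total dimension, and hence at most $D$ vertices. Each bad edge and each run contributes at most $2D$ arrows. The surviving relations lie over the special vertices and over the ends of the runs, with at most $D$ over each. Each of them is a sum, with signs, of at most $51\kappa$ paths of length at most two. By Lemmas \ref{shape} and \ref{good}, there are at most $16\kappa$ special vertices, and at most $26\kappa(2D^2+2D+2)$ bad edges and as many runs. Since $D=18\kappa$ and $\kappa=2N-2$, the bounds follow.
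\end{proof}

We can now prove the result on stacks stated in the introduction.

\begin{Theo}\label{stacks}
Let $N\ge2$. Consider the triples $(Q,\beta,\theta)$ such that $\theta$ is generic for $\beta$, the vector $\beta$ is $\theta$-stable, and the moduli space has dimension $N$. The stacks $\M(Q,\beta,\theta)$ fall into finitely many isomorphism classes. Each is an open and closed substack of a stack of semi-stable representations of a quiver with relations, of total dimension at most $cN^4$, where $c$ is an absolute constant.
\end{Theo}

\begin{proof}
By Proposition \ref{King}, $q(\beta)=1-N<0$. By Lemma \ref{classes}, we may replace $\theta$ by a real weight such that
\begin{equation}\label{verygen}
\theta(\gamma)\ne0\qquad\text{for all }\gamma\in\Z^{Q_0}\setminus\Q\beta.
\end{equation}
By \eqref{degzero}, our stack is $\M^{\rm gr}(Q,d,\theta)$, where $d$ is $\beta$ placed in degree zero.

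Let $i$ be a vertex without loops. Since $q(e_i)=1$ and $q(\beta)<0$, the vector $e_i$ is not proportional to $\beta$. So $\theta(e_i)\ne0$, and Proposition \ref{reflect} applies. It replaces $(\beta,\theta)$ by $(s_i\beta,\theta\circ s_i)$, and $d$ by a new graded dimension vector. This preserves the isomorphism class of the stack, the existence of a stable module, the value $q(\beta)$, and the condition \eqref{verygen}. We may thus apply any sequence of reflections.

As long as $(\beta,e_i)>0$ for some $i$, reflect at $i$; such a vertex has no loops. Each step lowers the sum of the entries of $\beta$, and $\beta$ remains the dimension vector of a module. So the process stops, and then $(\beta,e_i)\le0$ for all $i$. A stable module is indecomposable, so the support of $\beta$ is connected. Replace $Q$ by the full subquiver on this support. We are now in the situation of Section \ref{fund}.

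By Lemma \ref{shape}(1), the reflections $s_i$ with $i\in Z$ generate a finite Weyl group, and this group fixes $\beta$. By \eqref{verygen}, $\theta$ vanishes on none of its roots. Hence some element $w$ of this group satisfies $\theta(we_i)<0$ for all $i\in Z$. After the corresponding reflections, \eqref{neg} holds, and Proposition \ref{model} applies.

Up to isomorphism, only finitely many triples $(\Gamma,J,\gamma)$ satisfy conditions $(a)$ and $(b)$ of that proposition. For each of them, Lemma \ref{classes} leaves finitely many semi-stable loci. Each locus has finitely many connected components, and hence finitely many open and closed subschemes. This proves the theorem.
\end{proof}

\begin{Exam}\label{nongeneric}
Take the Kronecker quiver with three arrows from $1$ to $2$, and replace one arrow by an oriented path through $r$ new vertices. Let all entries of $\beta$ be one. Let $\theta$ take the value $1$ at the vertex $1$, the value $-1$ at the vertex $2$, and the value $0$ elsewhere. Then $\beta$ is $\theta$-stable, and the moduli space is $\PP^2$ for every $r$.

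A representation which is zero on all arrows of the path, but not on the other two arrows, is semi-stable. Its automorphism group has dimension $r+1$, the largest possible for a semi-stable representation. So these stacks are pairwise non-isomorphic, and Theorem \ref{stacks} fails without genericity.
\end{Exam}

\section{Arbitrary stability conditions and proof of Theorem \ref{main}}

In this section, all weights are integral and there are no relations. We first remove the hypothesis that $\theta$ is generic, and then the hypothesis that $\beta$ is stable.

\begin{Lemma}\label{perturb}
Suppose that $\beta$ is $\theta$-stable. There is a weight $\theta^+$, generic for $\beta$, such that $\beta$ is $\theta^+$-stable and the $\theta^+$-semi-stable locus $U^+$ satisfies
$$k[U^+]_{m\theta}=k[\rep(Q,\beta)]_{m\theta}\qquad\text{for all }m\ge0.$$
\end{Lemma}

\begin{proof}
Choose an integral weight $\eta$ which is generic for $\beta$, and an integer $C$ greater than $|\eta(\gamma)|$ for all $0\le\gamma\le\beta$. Put $\theta^+=C\theta+\eta$. On such a vector $\gamma$, the sign of $\theta^+$ is that of $\theta$ if $\theta(\gamma)\ne0$, and is that of $\eta$ otherwise. So $\theta^+$ is generic, and $\theta$-stable representations of dimension vector $\beta$ are $\theta^+$-stable. Moreover, $a\theta^++b\theta$ is $\beta$-equivalent to $\theta^+$ whenever $a>0$ and $b\ge0$.

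Let $g\in k[U^+]_{m\theta}$. Choose a non-zero polynomial $f$ of weight $a\theta^+$, for some $a>0$. For every $n\ge0$, the function $fg^n$ is regular on $U^+$ and has weight $a\theta^++nm\theta$. The semi-stable locus of this weight is $U^+$, so $fg^n$ is a polynomial by Lemma \ref{extend}. As this holds for all $n$, the function $g$ has no pole along any hypersurface. Thus $g$ is a polynomial.
\end{proof}

\begin{Prop}\label{stablecase}
For each $N$, there are finitely many $N$-dimensional varieties $M(Q,\beta,\theta)$ with $\beta$ being $\theta$-stable, up to isomorphism.
\end{Prop}

\begin{proof}
Write $M=M(Q,\beta,\theta)$. If $N=0$, then $M$ is a point. If $N=1$, then $M$ is a normal curve dominated by an open subset of an affine space. By L\"uroth's theorem, it is an open subset of $\PP^1$. By the case $m=0$ of Lemma \ref{extend}, its invertible regular functions are constant. So $M$ is $\PP^1$ or $\mathbb A^1$.

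Suppose that $N\ge2$. Choose representatives for the finitely many isomorphism classes of stacks in Theorem \ref{stacks}. With the notation of Lemma \ref{perturb}, the stack $[U^+/\GL(\beta)]$ is isomorphic to one of them, say $[U_0/G_0]$. Here $G_0$ is a product of general linear groups, and $U_0$ is a non-empty invariant open subset of an affine space $E_0$.

The character defined by $\theta$ gives a line bundle on $[U^+/\GL(\beta)]$, and hence a $G_0$-linearized line bundle on $U_0$. The underlying line bundle is trivial, since $U_0$ is open in an affine space. The linearization is then given by a cocycle $G_0\times U_0\to k^*$. By Rosenlicht's theorem, an invertible regular function on a product of irreducible varieties is a product of functions on the two factors; see \cite{KKV}. So the cocycle is a character $\chi$ of $G_0$. Comparing rings of sections and using Lemma \ref{perturb}, we obtain
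$$M\cong\Proj\bigoplus_{m\ge0}k[U^+]_{m\theta}\cong\Proj\bigoplus_{m\ge0}k[U_0]_{m\chi}.$$

Let $Y$ be obtained from $E_0$ by removing the irreducible components of $E_0\setminus U_0$ which have codimension one. Then $Y$ is an affine $G_0$-variety with $k[Y]=k[U_0]$. So $M$ is the good quotient of the $\chi$-semi-stable locus of $Y$.

It remains to recall why there are only finitely many such loci as $\chi$ varies; compare \cite{DH,Th}. The ring spanned by all semi-invariants of $Y$ is the ring of invariants of the derived group of $G_0$. It is generated by finitely many semi-invariants $f_1,\dots,f_r$, of weights $\chi_1,\dots,\chi_r$. A point $y$ is $\chi$-semi-stable if and only if $\chi$ lies in the rational cone spanned by those $\chi_i$ for which $f_i(y)\ne0$. The semi-stable locus therefore depends only on which of finitely many cones contain $\chi$.
\end{proof}

The following is the geometric form of the $\theta$-stable decomposition of Derksen and Weyman \cite{DW2}; see also Chindris and Kinser \cite{CK}. We include a short proof which allows oriented cycles.

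\begin{Prop}\label{decomp}
Suppose that $M(Q,\beta,\theta)$ is non-empty. Then there are distinct $\theta$-stable dimension vectors $\beta^{(1)},\dots,\beta^{(r)}$ and positive integers $m_1,\dots,m_r$ such that
$$M(Q,\beta,\theta)\cong\prod_{i=1}^r\Sym^{m_i}M(Q,\beta^{(i)},\theta).$$
\end{Prop}

\begin{proof}
Let $\gamma_1,\dots,\gamma_n$ be a sequence of $\theta$-stable dimension vectors with sum $\beta$. Consider the semi-stable points having a filtration whose successive quotients have these dimension vectors, in this order. They form a closed subset of $U$, because flag varieties are complete. The Jordan--H\"older filtrations show that finitely many such subsets cover $U$. As $U$ is irreducible, one of them equals $U$. Let the $\beta^{(i)}$ be the distinct terms of the corresponding sequence, and let the $m_i$ be their multiplicities.

Taking direct sums gives a morphism
$$\Phi\colon\prod_i\Sym^{m_i}M(Q,\beta^{(i)},\theta)\longrightarrow M(Q,\beta,\theta).$$
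The successive quotients in each of the above filtrations are semi-stable, since $\theta$ vanishes on every term. So $\Phi$ is surjective, by Proposition \ref{King}(2). Its fibres are finite, since a direct sum of stable representations has only finitely many decompositions up to isomorphism.

By the Krull--Schmidt theorem, $\Phi$ is injective on the dense open subset where all the entries are stable. The image of the complement of this subset has smaller dimension, so the general fibre of $\Phi$ is a single point. In characteristic zero, this implies that $\Phi$ is birational. Its target is normal, so Zariski's main theorem shows that it is an open immersion. Being surjective, it is an isomorphism.
\end{proof}

Our main theorem follows.

\begin{Theo}\label{main}
For each $N\ge 0$, there are only finitely many quiver moduli spaces of dimension $N$, up to isomorphism.
\end{Theo}

\begin{proof}
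Decompose a quiver moduli space of dimension $N$ as in Proposition \ref{decomp}, and put $N_i=\dim M(Q,\beta^{(i)},\theta)$. The factors with $N_i=0$ are points and may be omitted. Since $\sum_im_iN_i=N$, there are finitely many possibilities for the list of the remaining pairs $(m_i,N_i)$. For each $N_i$, Proposition \ref{stablecase} leaves finitely many possibilities for $M(Q,\beta^{(i)},\theta)$.
\end{proof}

We end with the application to configurations of flags.

\begin{Cor}\label{flags}
For each $N$, only finitely many $N$-dimensional varieties, up to isomorphism, are GIT quotients of a product of partial flag varieties of $k^r$ by $\SL_r$. Here $r$, the number and types of the factors, and the ample line bundle are all allowed to vary.
\end{Cor}

\begin{proof}
Such a quotient is a quiver moduli space, by a standard construction which is used in \cite{DW1} for three factors. Take a star-shaped quiver with one arm for each factor, oriented towards the centre. Put $r$ at the centre, and put the dimensions of the subspaces in each flag along the corresponding arm. An ample line bundle is given by positive integers at the vertices of the arms. The sections of its powers are the functions of the corresponding weights for the groups at these vertices.

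Replacing the line bundle by its $r$-th power does not change the quotient. After doing so, there is an integral weight at the centre for which $\theta(\beta)=0$. The $\SL_r$-invariant sections of the $m$-th power of the line bundle are then the functions of weight $m\theta$. Hence the quotient is $M(Q,\beta,\theta)$, and Theorem \ref{main} applies.
\end{proof}

\end{document}
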